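# Universality of the dilute Bose gas energy up to order ρ³

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two three-dimensional Bose gases with repulsive, radial, finite-range interactions of the same scattering length have ground state energy densities that differ by $O(\rho^3)$. Hard cores are allowed. The energy is therefore universal beyond Wu's logarithmic term, up to the order at which universality is predicted to fail. We prove the same estimate for low-lying eigenvalues in finite volume. Combined with known results for soft potentials, this gives Wu's third-order upper bound for hard spheres in the thermodynamic limit. In the Gross–Pitaevskii regime it gives the Bogoliubov excitation spectrum and the two-sided third-order energy expansion for hard spheres.

## 1. Introduction

### 1.1 The problem

Let $\mathcal V_R$ be the set of measurable radial functions $v:\mathbb R^3\to[0,\infty]$ that vanish for $|x|>R$. The scattering length $a=a(v)\le R$ is defined by
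$$8\pi a=\inf\Big\{\int 2|\nabla\phi|^2+v|\phi|^2 \;:\; \phi-1\in\dot H^1(\mathbb R^3)\Big\}.$$
On the torus $\Lambda=\mathbb R^3/L\mathbb Z^3$ consider the quadratic form
$$H_N=\sum_{i=1}^N-\Delta_i+\sum_{i<k}v(x_i-x_k),\qquad \rho=N/L^3 .$$
Let $E^{(0)}(v)\le E^{(1)}(v)\le\dots$ be its min-max values on symmetric functions. Let $e_v(\rho)=\lim E^{(0)}(v)/L^3$ as $N,L\to\infty$ at fixed $\rho$. This limit exists and does not depend on the boundary conditions [Ru, Ro].

Lee, Huang and Yang [LHY], Wu [Wu], Hugenholtz and Pines [HP] and Sawada [Sa] predicted that $e_v(\rho)=e_{\rm Wu}(\rho)+O(\rho^3)$, where
$$e_{\rm Wu}(\rho)=4\pi a\rho^2\Big[1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+8\Big(\frac{4\pi}3-\sqrt3\Big)\rho a^3\log(\rho a^3)\Big].$$
This contains a *universality conjecture*: up to an error $O(\rho^3)$, the energy depends on $v$ only through $a$. The term of order $\rho^3$ is predicted to depend on other features of $v$ [BN, Ta]. We prove the universality conjecture.

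### 1.2 Best previous results

**Thermodynamic limit.** The leading term is due to Dyson [Dy] and Lieb–Yngvason [LY]. Fournais and Solovej [FS] proved the lower bound to second order, including for hard cores. The second-order upper bound was proved for soft potentials by Yau–Yin [YY] and Basti–Cenatiempo–Schlein [BCS]. In 2026, Basti, Brooks, Cenatiempo, Olgiati and Schlein proved it for hard spheres and for general potentials [BBCOS].

Together these results give
$$|e_v(\rho)-e_{\tilde v}(\rho)|\le C\rho^{5/2+\delta}\quad\text{if } a(v)=a(\tilde v),$$
for a small $\delta>0$. To my knowledge, universality at the order of Wu's term was not known even for smooth potentials.

At third order, Brooks, Oldenburg, Saint Aubin and Schlein [BOSS, Theorem 1] proved that, for $v\in\mathcal V_R\cap L^2$ with $a>0$ and for small $\rho$,
$$e_v(\rho)\le e_{\rm Wu}(\rho)+C\rho^3. \tag{1}$$

**Gross–Pitaevskii regime.** Let $\mathcal E_N^{(j)}$ be the eigenvalues of $\sum_i-\Delta_i+\sum_{i<k}N^2v(N(x_i-x_k))$ on the unit torus. Let $0=\lambda_0<\lambda_1\le\dots$ list, with multiplicity, the finite sums $\sum_p n_p\sqrt{|p|^4+16\pi ap^2}$, where $n_p\in\mathbb N_0$ and $p\in2\pi\mathbb Z^3\setminus\{0\}$.

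For $v\in\mathcal V_R\cap L^3$, Boccato, Brennecke, Cenatiempo and Schlein [BBCS, Theorem 1.1] proved that, for each $j$,
$$\mathcal E_N^{(j)}-\mathcal E_N^{(0)}=\lambda_j+O(N^{-1/4}). \tag{2}$$
For the same class, Caraci, Olgiati, Saint Aubin and Schlein [COSS, Theorem 1.1] proved
$$\begin{aligned}\mathcal E_N^{(0)}={}&4\pi a(N-1)+e_\Lambda a^2-\frac12\sum_{p\neq0}\Big[p^2+8\pi a-\sqrt{|p|^4+16\pi ap^2}-\frac{(8\pi a)^2}{2p^2}\Big]\\&-64\pi\Big(\frac{4\pi}3-\sqrt3\Big)a^4\,\frac{\log N}N+O\Big(\frac{\sqrt{\log N}}N\Big).\end{aligned}\tag{3}$$
Here $e_\Lambda$ is the explicit numerical constant defined in [COSS]. For hard spheres, an upper bound matching the first line of (3) was proved in [BCOPS]. I know of no earlier proof of (2) or (3) for hard spheres.

### 1.3 New results

**Theorem 1 (universality).** Let $0<a\le R$ and $K\ge1$. There are $c,C>0$, depending only on $a,R,K$, with the following property. Let $v,\tilde v\in\mathcal V_R$ both have scattering length $a$. Let $\rho\le c$ and $L\ge\rho^{-1/2}$.

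1. We have $|E^{(0)}(v)-E^{(0)}(\tilde v)|\le CN\rho^2$. In particular,
$$|e_v(\rho)-e_{\tilde v}(\rho)|\le C\rho^3 .$$
2. If also $N\rho\le c$, then $|E^{(j)}(v)-E^{(j)}(\tilde v)|\le CN\rho^2$ for every $j$ with $E^{(j)}(\tilde v)\le E^{(0)}(\tilde v)+K\rho$.

**Corollary.** The statements (1), (2) and (3) hold for every $v\in\mathcal V_R$ with $a>0$, in particular for hard spheres.

The lower bound matching (1) in the thermodynamic limit is not proved here. By Theorem 1 and scaling, it now suffices to prove it for one potential of one's choice.

Theorem 1 follows from a description of the short-range correlations. For bounded $v$, let $f$ be the zero-energy scattering solution:
$$(-2\Delta+v)f=0,\qquad f\to1\text{ at infinity}.$$
Normalize wave functions by $L^{-3N}\int|\Psi|^2=1$, and put
$$g_k(x_1,\dots,x_k)=L^{-3(N-k)}\int|\Psi|^2\,dx_{k+1}\cdots dx_N .$$
If $|\Psi|^2$ is translation invariant, write $g_2(x_1,x_2)=g(x_1-x_2)$. Let $\bar g(s)$ be the average of $g$ over the sphere of radius $s$.

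**Theorem 2 (pair correlation).** Let $a_0,R,K>0$. There are $c,C>0$, depending only on these numbers, with the following property. Let $v\in\mathcal V_R$ be bounded with $a(v)\ge a_0$, and let $\rho\le c$ and $L\ge\rho^{-1/2}$. Let $\Psi$ be a normalized symmetric eigenfunction of $H_N$, with eigenvalue $E\le E^{(0)}(v)+K\rho$ and with $|\Psi|^2$ translation invariant. Then there is $\kappa\in[0,C]$ such that
$$\Big|\frac{\bar g(s)}{f(s)^2}-\kappa\Big|\le C\rho\qquad\text{for } 0\le s\le R. \tag{4}$$

The constants do not depend on $\|v\|_\infty$. Proportionality of $g$ to $f^2$ at short distances is a familiar prediction in physics; see for example [CS].

### 1.4 Method

The starting point is an idea of Erdős, Michelangeli and Schlein [EMS], who studied how correlations form in the time evolution of a product state. They decouple one pair from the other particles and divide the wave function by $f(x_1-x_2)$. This turns the pair Hamiltonian into a weighted Laplacian. The quotient then becomes flat in a window around the collision, because only the zero-energy mode remains there.

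We apply this idea to eigenfunctions, with elliptic decay in place of dispersion. We iterate it, as in Campanato's regularity method, over all dyadic windows between the range of $v$ and the healing length $\rho^{-1/2}$. The deviation from flatness is $O(\rho^{1/2})$ in amplitude. It enters the spherical average quadratically, which gives (4).

We then deform one potential into another at fixed scattering length. Along the deformation $\int\dot v f^2=0$, so the main term of (4) drops out of the Feynman–Hellmann formula.

The proofs of Theorems 1 and 2 use neither condensation nor any energy expansion. The results (1)–(3) are used only for the Corollary.

## 2. Conventions

Replace $R$ by $\max(1,2R)$ and take this as the unit of length. This preserves the hypothesis $\rho L^2\ge1$. So we may assume
$$R=1,\qquad a\le \tfrac12,\qquad \xi:=\rho^{-1/2}\le L .$$
Note that $N\ge\rho^{-1/2}$ is large.

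In Sections 3–6, $v$ and $\Psi$ are as in Theorem 2, $\rho$ is small, and constants depend only on $a_0$ and $K$. Since $v$ is bounded, $\Psi$ and $f$ are $C^1$ and locally in $W^{2,p}$ for all $p<\infty$. The function $f$ is radial and nondecreasing, $0<f\le1$, and $f(s)=1-a/s\ge\frac12$ for $s\ge1$.

Hilbert space norms over powers of $\Lambda$ use the probability measure $dx/L^3$ in each variable. Integrals that are written out use Lebesgue measure. We write $\langle F\rangle=\langle\Psi,F\Psi\rangle$.

Let $E_n$ be the ground state energy of $H_n$ on the same torus, with $E_0=0$. By the Perron–Frobenius theorem it is the same with or without Bose symmetry.

If $\Phi$ is an eigenfunction of a Schrödinger operator $H$ with eigenvalue $\lambda$, and $\theta$ is real and Lipschitz, then
$$\langle\theta\Phi,(H-\lambda)\theta\Phi\rangle=\|\Phi\nabla\theta\|^2. \tag{5}$$
For the standard Feynman–Kac formulas used below, see [CZ].

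## 3. The four-particle density is bounded

**Lemma 1.** For $0\le n<N$ we have $0\le E_{n+1}-E_n\le C\rho$.

*Proof.* The lower bound follows from $v\ge0$. For the upper bound we use a nearest-neighbour factor, as in [Dy]. Let $\Phi$ be the ground state of $H_n$, and set
$$F(x,x_1,\dots,x_n)=\min\{1,(\min_i|x-x_i|-1)_+\}.$$
Then $F\,v(x-x_i)=0$ for all $i$. For all $x_1,\dots,x_n$,
$$L^{-3}\int|\nabla F|^2dx\le C\rho,\qquad L^{-3}\int F^2dx\ge1-C\rho ,$$
where the gradient is in all variables. Apply (5) to $-\Delta_x+H_n$ and use $F\Phi$ as a trial state. ∎

**Lemma 2.** There is $c_1>0$ such that, for every cube $D$ of side $s\ge4$, every $n\ge1$ and every $\phi\in H^1(D^n)$,
$$\int_{D^n}\Big(|\nabla\phi|^2+\sum_{i<k}v(x_i-x_k)|\phi|^2\Big)\ge c_1s^{-3}(n-1)\int_{D^n}|\phi|^2 .$$

*Proof.* By forming $\lfloor n/2\rfloor$ disjoint pairs we reduce to $n=2$. Let $D'$ be the concentric cube of side $s/2$. Fix $x_2\in D'$, let $B\subset D$ be the unit ball around $x_2$, and put $\varphi=\phi(\cdot,x_2)$. With $v$ and $f$ centred at $x_2$, integration by parts gives
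$$\int_B\big(2|\nabla\varphi|^2+v|\varphi|^2\big)=2\int_Bf^2|\nabla(\varphi/f)|^2+\frac{2f'(1)}{f(1)}\int_{\partial B}|\varphi|^2\ge2a\int_{\partial B}|\varphi|^2 .$$

Let $\varphi_D$ be the mean of $\varphi$ over $D$. The scale-invariant inequality $\|\varphi-\varphi_D\|_{L^6(D)}\le C\|\nabla\varphi\|_{L^2(D)}$ and the trace inequality on $B$ give
$$|\varphi_D|^2\le C\int_{\partial B}|\varphi|^2+C\int_D|\nabla\varphi|^2 .$$
With Poincaré's inequality we obtain
$$\int_D|\varphi|^2\le Cs^3\int_D\big(|\nabla\varphi|^2+v|\varphi|^2\big).$$
Integrate this over $x_2\in D'$. To finish, use Poincaré's inequality in $x_2$ in the form
$$\int_D|\phi|^2dx_2\le C\int_{D'}|\phi|^2dx_2+Cs^2\int_D|\nabla_2\phi|^2dx_2 .\qquad∎$$

**Lemma 3.** We have $g_4\le C$ everywhere. Consequently $g\le C$.

*Proof.* Tile $\Lambda$ by cubes of side $d\in[\xi/8,\xi/4]$, and put $M=\rho d^3$. Let $Q$ be a tile and $Q^*$ the union of $Q$ and its 26 neighbours. Let $n_Q$ and $n_{Q^*}$ count the particles in these sets.

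*Step 1: an operator inequality.* Choose nonnegative Lipschitz functions $\chi,\tilde\chi$ such that $\chi^2+\tilde\chi^2=1$, $\chi=1$ on $Q$, $\chi=0$ outside $Q^*$, and both gradients are at most $C/d$. For $S\subset\{1,\dots,N\}$ put
$$\chi_S=\prod_{i\in S}\chi(x_i)\prod_{i\notin S}\tilde\chi(x_i).$$
Then $\sum_S\chi_S^2=1$ and $\sum_S|\nabla\chi_S|^2\le C\rho\, n_{Q^*}$. The IMS localization formula gives
$$H_N\ge\sum_S\chi_SH_N\chi_S-C\rho\,n_{Q^*}.$$
In each term, drop the interactions between $S$ and its complement. By Lemma 1, the complement has energy at least $E_N-C\rho|S|$.

The particles of $S$ lie in $Q^*$, and we use the cell method of [LY]. Let $\Gamma\ge1$ be a constant to be chosen. If $\rho$ is small depending on $\Gamma$, we can divide $Q^*$ into cubes of side $s\ge4$ with $\Gamma\rho\le c_1s^{-3}\le8\Gamma\rho$. There are at most $C\Gamma M$ such cubes. Apply Lemma 2 in each cube, for each assignment of particles to cubes. This shows that the particles of $S$ have energy at least $\Gamma\rho(|S|-C\Gamma M)$.

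Wherever $\chi_S\neq0$ we have $n_Q\le|S|\le n_{Q^*}$. Hence
$$H_N-E_N\ge\rho\,\big(\Gamma n_Q-Cn_{Q^*}-C\Gamma^2M\big), \tag{6}$$
with $C$ independent of $\Gamma$.

*Step 2: a moment bound.* Let $\theta=(\sum_i\chi(x_i))^{3/2}$. Then $n_Q^3\le\theta^2\le n_{Q^*}^3$ and $|\nabla\theta|^2\le C\rho\,n_{Q^*}^2$. Take the expectation of (6) in $\theta\Psi$, and use (5) and $E-E_N\le K\rho$. This gives
$$\Gamma\langle n_Q^4\rangle\le C\langle n_{Q^*}^4\rangle+C\Gamma^2M\langle n_{Q^*}^3\rangle .$$
By translation invariance, $n_*=\langle n_Q^4\rangle^{1/4}$ is the same for all tiles, so $\langle n_{Q^*}^4\rangle^{1/4}\le27n_*$. Thus
$$\Gamma n_*^4\le C'n_*^4+C'\Gamma^2Mn_*^3,$$
with $C'\geq 1$ independent of $\Gamma$. Choosing $\Gamma=2C'$ gives $n_*\le CM$.

*Step 3: the pointwise bound.* This step is a semigroup version of the Schrödinger inequalities of [HO]. Let $t=\xi^2$. In the Feynman–Kac formula for $\Psi=e^{tE}e^{-tH_N}\Psi$, drop all interactions that involve particles $1,\dots,4$. Then
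$$|\Psi|\le e^{tE}\big(e^{t(\Delta_1+\dots+\Delta_4)}\otimes e^{-tH_{N-4}}\big)|\Psi| .$$
Take the $L^2$ norm in the last $N-4$ variables. By Lemma 1, $t(E-E_{N-4})\le C$. So $\sqrt{g_4}\le Ce^{t\Delta}\sqrt{g_4}$, and Jensen's inequality gives $g_4\le Ce^{t\Delta}g_4$.

Let $p$ be the heat kernel of $\Lambda$ at time $t$, with respect to Lebesgue measure. It is a periodized Gaussian of width comparable to $d$. Hence $\sum_Q\sup_{x\in Q}p(w-x)\le Cd^{-3}$ for all $w$. By symmetry of $\Psi$ and the inequalities of Hölder and Minkowski,
$$g_4(w_1,\dots,w_4)\le\frac{CL^{12}}{N^4}\Big\langle\prod_{i=1}^4\sum_{k=1}^Np(w_i-x_k)\Big\rangle\le C\Big(\frac{n_*}{\rho d^3}\Big)^4\le C.\qquad∎$$

## 4. The decoupled pair is flat

Write $x_1=z+y/2$ and $x_2=z-y/2$, with $z\in\Lambda$ and $y\in\mathbb R^3$, $|y|\le L/2$. Regard $\Psi$ as a function $\Psi(y)$ with values in $\mathfrak K=L^2(\Lambda_z\times\Lambda^{N-2})$. Then
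$$\|\Psi(y)\|^2=g(y)\le C .$$
We have $H_N-E_{N-2}=h+A+I$, where
$$h=-2\Delta_y+v(y),\qquad A=-\tfrac12\Delta_z+H_{N-2}-E_{N-2},\qquad I=\sum_{i=1,2}\,\sum_{j\ge3}v(x_i-x_j).$$
The operator $A$ acts on $\mathfrak K$ and does not depend on $y$. It is nonnegative and has an orthonormal eigenbasis.

Let $B_r=\{|y|<r\}$. Call a bounded function $u:\overline{B_r}\to\mathfrak K$ *decoupled* if it solves $(h+A)u=0$ componentwise. This means that, for each basis vector $e$ with $Ae=\lambda e$, the function $\langle e,u(y)\rangle$ is continuous on $\overline{B_r}$ and is annihilated by $h+\lambda$ in $B_r$.

Let $m_u(s)$ be the average of $\|u(y)\|^2/f(y)^2$ over the sphere $|y|=s$.

**Lemma 4.** Let $r\ge4$ and let $u$ be decoupled in $B_r$. Then $m_u$ is nondecreasing. The expression $[u]=(m_u(1)-m_u(0))^{1/2}$ is a seminorm on decoupled functions, and
$$[u]\le\frac Cr\sup_{|y|=r}\|u(y)\| .$$

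*Proof.* As in [EMS], we have $h(f\psi)=-2f^{-1}\operatorname{div}(f^2\nabla\psi)$. Expand $u/f$ in eigenvectors of $A$ and in spherical harmonics, and separate real and imaginary parts. Then $m_u(s)=\sum\phi(s)^2$. Each coefficient $\phi$ is real, $\phi$ and $\phi'$ are bounded near $0$, and
$$(s^2f^2\phi')'=\big(l(l+1)+\tfrac12\lambda s^2\big)f^2\phi \tag{7}$$
for some $l\in\mathbb N_0$ and $\lambda\ge0$.

By (7), $s^2f^2\phi\phi'$ is nondecreasing. It vanishes at $0$, so $\phi^2$ is nondecreasing. Therefore $m_u$ is nondecreasing. The quadratic form $m_u(1)-m_u(0)$ is thus nonnegative, and its square root is a seminorm.

Changing the sign of $\phi$ if necessary, we may assume $\phi\ge0$ and $\phi'\ge0$. We claim that
$$\phi(1)^2-\phi(0)^2\le Cr^{-2}\phi(r)^2. \tag{8}$$

*Case $l=0$.* Integrate (7) and use that $f$ and $\phi$ are nondecreasing. This gives $\phi'(s)\le\lambda s\phi(s)/6$, so
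$$\phi(1)^2-\phi(0)^2\le\lambda\phi(1)^2/6 .$$
Since $\frac12\le f\le1$ on $[1,\infty)$, integrating (7) also gives $\phi'(s)\ge c\lambda s\phi(1)$ for $s\ge2$. Hence $\phi(r)\ge(1+c\lambda r^2)\phi(1)$. It follows that $\lambda\phi(1)^2\le Cr^{-2}\phi(r)^2$, which proves (8).

*Case $l\ge1$.* On $[1,r]$ the function $w=f\phi$ solves the radial equation without potential, so $(s^2w')'\ge2w$. Also $w'(1)\ge0$. Since
$$(s^3w'-s^2w)'=s\big[(s^2w')'-2w\big]\ge0,$$
we get $(w/s)'\ge-w(1)s^{-4}$. Therefore $w(r)/r\ge\frac23w(1)$, and $\phi(1)\le3\phi(r)/r$. This proves (8).

Summing (8) over all coefficients gives $[u]^2\le Cr^{-2}m_u(r)$. Since $f(r)\ge\frac12$, the lemma follows. ∎

## 5. The cost of decoupling

Let $Y$ be Brownian motion with generator $2\Delta$, started at $y\in\overline{B_r}$, where $r\ge4$. Let $\tau$ be its exit time from $B_r$. Put
$$\varepsilon=r^{-2},\qquad \Theta=\exp\Big(-\int_0^\tau v(Y_t)\,dt\Big).$$

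**Lemma 5.** We have $\mathbb E\,e^{6\varepsilon\tau}\le2$ and $\mathbb E\,[e^{6\varepsilon\tau}\Theta]\le4f(y)$.

*Proof.* The function $\varphi=2-\varepsilon|y|^2$ takes values in $[1,2]$ on $\overline{B_r}$. It satisfies
$$-2\Delta\varphi=12\varepsilon\ge6\varepsilon\varphi,\qquad h(f\varphi)=12\varepsilon f+8\varepsilon|y|f'\ge6\varepsilon f\varphi .$$
By Itô's formula, which is valid for these $W^{2,p}$ functions, the processes
$$e^{6\varepsilon t}\varphi(Y_t)\qquad\text{and}\qquad e^{6\varepsilon t-\int_0^tv(Y)}(f\varphi)(Y_t),$$
stopped at $\tau$, are nonnegative supermartingales. The claims follow from Fatou's lemma and $f(r)\ge\frac12$. ∎

Define
$$u_r(y)=\mathbb E\big[\Theta\,e^{-\tau A}\,\Psi(Y_\tau)\big].$$
Apply the Feynman–Kac formula for the Dirichlet problem to each component. It shows that $u_r$ is decoupled in $B_r$ and equals $\Psi$ on $\partial B_r$.

By Lemma 1 we can fix $c_2\in(0,\frac12)$ such that $E-E_{N-4}\le r^{-2}$ whenever $r\le c_2\xi$.

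**Lemma 6.** For $4\le r\le c_2\xi$ and $|y|\le r$,
$$\|\Psi(y)-u_r(y)\|\le C\big(\rho r^2+\rho^{1/2}r^{3/4}\big). \tag{9}$$
For $|y|\le4$,
$$\big|\,\|\Psi(y)\|^2-\|u_4(y)\|^2\big|\le C\rho f(y)^2. \tag{10}$$

*Proof.* Let $X=(X_1,\dots,X_N)$ be independent Brownian motions on $\Lambda$ with generator $\Delta$, started at $(x_1,\dots,x_N)$. We realize $X_{1}=Z+Y/2$ and $X_2=Z-Y/2$, where $Z$ has generator $\frac12\Delta$ and is independent of $Y$. Let $V_0$ be the total interaction potential minus $I$.

*Step 1: a majorant.* For a path functional $\zeta\ge0$, define a function of the starting point by
$$T[\zeta]=\mathbb E\Big[\zeta\;e^{E\tau-\int_0^\tau V_0(X)}\,|\Psi(X(\tau))|\Big].$$
Suppose that $\zeta$ depends only on the paths with labels in a four-element set $J=\{1,2,j,k\}$. Drop from $V_0$ all terms that involve $j$ or $k$. Then condition on the paths in $J$, which determine $\tau$.

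The expectation over the remaining paths is $e^{-\tau H_{N-4}}|\Psi(X_J(\tau),\cdot)|$. By Lemma 3 its norm is at most $Ce^{-\tau E_{N-4}}$. Minkowski's inequality gives, for fixed $x_J$,
$$\|T[\zeta]\|_{L^2(x_i:\,i\notin J)}\le C\,\mathbb E\big[\zeta\,e^{\varepsilon\tau}\Theta\big]. \tag{11}$$
The same argument applies with $\tau\wedge t$ in place of $\tau$.

*Step 2: comparing $\Psi$ and $u_r$.* The process $e^{Et-\int_0^t(V_0+I)}\Psi(X(t))$ is a martingale. Stop it at $\tau\wedge t$ and let $t\to\infty$. By Step 1 and Lemma 5, the contribution of $\{\tau>t\}$ tends to zero in $\mathfrak K$, and the rest is dominated by $T[1]$.

Put $\mu=E-E_{N-2}$, so that $0\le\mu\le C\rho$. We obtain the first formula below. The second is the definition of $u_r$, with $e^{-\tau A}$ written as a path integral:
$$\Psi=\mathbb E\big[e^{-\int_0^\tau I}\,e^{E\tau-\int_0^\tau V_0}\,\Psi(X(\tau))\big],\qquad u_r=\mathbb E\big[e^{-\mu\tau}\,e^{E\tau-\int_0^\tau V_0}\,\Psi(X(\tau))\big].$$

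For $j\ge3$, let $\zeta_j$ be the indicator that $X_j$ comes within distance $1$ of $X_1$ or $X_2$ at some time $t\le\tau$. Then $1-e^{-\int_0^\tau I}\le\sum_j\zeta_j$. Therefore
$$|\Psi|,\ |u_r|\le T[1],\qquad|\Psi-u_r|\le\mu T[\tau]+\sum_{j\ge3}T[\zeta_j]. \tag{12}$$

*Step 3: collision estimates.* Fix $y$ and $z$, and put $q(x_j)=\mathbb E[\zeta_je^{\varepsilon\tau}]$. We claim that
$$\int_\Lambda q\le Cr^2,\qquad\int_\Lambda q^2\le Cr^{3/2}. \tag{13}$$
It suffices to treat collisions with $X_1$. Write $X_j(t)-X_1(t)=x_j-x_1+W(t)$, where $W$ is a Brownian motion in $\mathbb R^3$ with generator $2\Delta$, started at $0$. Neither $W$ nor $\tau$ depends on $x_j$.

Let $\delta_n=\sup_{n\le t\le n+1}|W(t)-W(n)|$. These variables are identically distributed and have finite moments of all orders. The set of $x_j$ for which a collision occurs by time $\tau$ has volume at most
$$C\sum_{0\le n\le\tau}(1+\delta_n)^3. \tag{14}$$
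Use $1_{n\le\tau}\le e^{\varepsilon(\tau-n)}$, the Cauchy–Schwarz inequality and Lemma 5. This gives
$$\int q\le C\sum_{n\ge0}e^{-\varepsilon n}\,\mathbb E\big[e^{2\varepsilon\tau}(1+\delta_n)^3\big]\le Cr^2 .$$

For the second bound, let $\sigma$ be the first collision time. We have $1_{\sigma\le\tau}\,e^{\varepsilon\tau}\le e^{3\varepsilon\tau/2}e^{-\varepsilon\sigma/2}$. Hölder's inequality with exponents $4$ and $4/3$, together with Lemma 5, gives
$$q\le C\big(\mathbb E\,e^{-2\varepsilon\sigma/3}\big)^{3/4}.$$
In $\mathbb R^3$, the hitting time of the unit ball from $|x|\ge1$ has Laplace transform $|x|^{-1}e^{-\sqrt{\lambda/2}\,(|x|-1)}$ at parameter $\lambda$. Summing over periodic images, we get
$$\mathbb E\,e^{-2\varepsilon\sigma/3}\le C\,G(x_j-x_1),\qquad G(x)=\sum_{n\in\mathbb Z^3}\frac{e^{-|x+nL|/(2r)}}{|x+nL|}.$$
On $[-L/2,L/2]^3$, the terms with $n\ne0$ sum to at most $CL^{-1}e^{-cL/r}$, because $r\le L$. Hence $\int_\Lambda G^{3/2}\le Cr^{3/2}$. This proves (13).

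*Step 4: proof of (9).* By (11) and Lemma 5, $\|\mu T[\tau]\|\le C\rho r^2$.

For $j\ne k$, apply the Cauchy–Schwarz inequality in the variables outside $\{1,2,j,k\}$, and then use (11) and (13). For $j=k$, do the same with an arbitrary fourth label. We obtain
$$\langle T[\zeta_j],T[\zeta_k]\rangle\le CL^{-6}r^4\quad(j\neq k),\qquad\|T[\zeta_j]\|^2\le CL^{-3}r^{3/2}.$$
So $\|\sum_jT[\zeta_j]\|^2\le C(\rho^2r^4+\rho r^{3/2})$. Now (12) gives (9).

*Step 5: proof of (10).* Let $r=4$. Up to time $\tau$ we have $|Y|\le4$. So $\zeta_j=1$ forces $|X_j-Z|\le3$ at some time $t\le\tau$.

The process $X_j-Z$ is independent of $Y$. Condition on $Y$ and apply the covering bound (14) to this process. With Lemma 5 we get
$$\int\mathbb E\big[\zeta_je^{\varepsilon\tau}\Theta\big]dx_j\le C\,\mathbb E\big[(1+\tau)e^{\varepsilon\tau}\Theta\big]\le Cf(y).$$
For $\zeta=1$ and $\zeta=\tau$, the right side of (11) is also at most $Cf(y)$. Consequently
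$$\langle T[1],T[\zeta_j]\rangle\le CL^{-3}f(y)^2,\qquad\langle T[1],T[\tau]\rangle\le Cf(y)^2 .$$
By (12),
$$\big|\,\|\Psi(y)\|^2-\|u_4(y)\|^2\big|\le2\Big\langle T[1],\ \mu T[\tau]+\sum_jT[\zeta_j]\Big\rangle\le C\rho f(y)^2.\qquad∎$$

## 6. Proof of Theorem 2

Let $r_*$ be the largest power of $2$ with $r_*\le c_2\xi$. By Lemmas 3 and 4,
$$[u_{r_*}]\le C/r_*\le C\rho^{1/2}.$$

Let $r$ be a power of $2$ with $4\le r<r_*$. The function $u_r-u_{2r}$ is decoupled in $B_r$ and equals $\Psi-u_{2r}$ on $\partial B_r$. By Lemma 4 and (9),
$$[u_r-u_{2r}]\le C\big(\rho r+\rho^{1/2}r^{-1/4}\big).$$
Both terms are geometric in dyadic $r$. The triangle inequality therefore gives
$$[u_4]\le C\big(\rho^{1/2}+\rho r_*\big)\le C\rho^{1/2}.$$

Put $\kappa=m_{u_4}(0)$. Since $m_{u_4}$ is nondecreasing, $\kappa\le m_{u_4}(4)\le C$ and
$$0\le m_{u_4}(s)-\kappa\le[u_4]^2\le C\rho\qquad(0\le s\le1).$$
By (10), $|\bar g(s)/f(s)^2-m_{u_4}(s)|\le C\rho$. These two estimates prove (4). ∎

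## 7. Proof of Theorem 1 and the Corollary

We keep the normalization $R=1$, $a\le\frac12$. Let $b$ be the indicator function of the unit ball. The map
$$\beta\mapsto a(\beta b)=1-\frac{\tanh\sqrt{\beta/2}}{\sqrt{\beta/2}}$$
is an increasing homeomorphism from $[0,\infty)$ onto $[0,1)$. Let $\beta_{a'}$ be the height that gives scattering length $a'$. We compare both potentials with $\beta_ab$. Write $\gamma_j(w)=E^{(j)}(w)-E^{(0)}(w)$.

**Step 1: a path of constant scattering length.** For bounded $w,w'\in\mathcal V_1$, Green's identity gives
$$8\pi\big(a(w)-a(w')\big)=\int(w-w')f_wf_{w'} . \tag{15}$$
The formula $f_w(y)=\mathbb E\exp(-\int_0^\infty w(Y_t)dt)$ gives $\|f_w-f_{w'}\|_\infty\le C\|w-w'\|_\infty$.

Let $v\in\mathcal V_1$ be bounded, with $a'=a(v)\in[a/2,a]$. For $\alpha\in[0,1]$, continuity and strict monotonicity give a unique $\beta(\alpha)\in[0,\beta_{a'}]$ such that
$$v_\alpha=\alpha v+\beta(\alpha)b$$
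has scattering length $a'$. We have $v_0=\beta_{a'}b$ and $v_1=v$.

Let $f_\alpha$ be the scattering solution of $v_\alpha$. By (15), the function $\beta$ is $C^1$, with
$$\beta'=-\frac{\int vf_\alpha^2}{\int bf_\alpha^2}\le0 .$$
Thus $\dot v_\alpha=v+\beta'b$ satisfies
$$\int\dot v_\alpha f_\alpha^2=0,\qquad\int|\dot v_\alpha|f_\alpha^2\le2|\beta'|\int bf_\alpha^2\le C|\beta'|,\qquad\int_0^1|\beta'|\,d\alpha\le\beta_{1/2}. \tag{16}$$
None of these bounds depends on $\|v\|_\infty$.

**Step 2: differentiating the eigenvalues.** The function $\alpha\mapsto E^{(j)}(v_\alpha)$ is Lipschitz. By first-order perturbation theory, its right derivative is an eigenvalue of the compression of $\sum_{i<k}\dot v_\alpha(x_i-x_k)$ to the corresponding eigenspace. This compression commutes with translations. So the derivative is the expectation of $\sum_{i<k}\dot v_\alpha(x_i-x_k)$ in an eigenfunction $\Psi$ of definite total momentum. For such $\Psi$, the density $|\Psi|^2$ is translation invariant.

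Suppose that $\gamma_j(v_\alpha)\le(K+3)\rho$. Apply Theorem 2 with $a_0=a/2$ and with $K+3$ in place of $K$. Since $\dot v_\alpha$ is radial, (16) gives
$$\Big|\frac{d}{d\alpha}E^{(j)}(v_\alpha)\Big|=\frac{N(N-1)}{2L^3}\Big|\int\dot v_\alpha\,\big(\bar g-\kappa f_\alpha^2\big)\Big|\le CN\rho^2|\beta'(\alpha)| . \tag{17}$$
For $j=0$ this holds along the whole path. Integrating gives
$$|E^{(j)}(v)-E^{(j)}(\beta_{a(v)}b)|\le CN\rho^2 \tag{18}$$
for $j=0$.

Now let $j\geq1$ and $N\rho\le c$, with $c$ small. On any interval where $\gamma_j(v_\alpha)\le(K+3)\rho$, estimate (17) shows that $\gamma_j(v_\alpha)$ varies by at most $CN\rho^2\le\rho/2$. Suppose that $\gamma_j\le(K+2)\rho$ at one endpoint of the path. By continuity, $\gamma_j\le(K+3)\rho$ along the whole path. So (18) holds for this $j$ as well.

**Step 3: unbounded potentials.** Let $v\in\mathcal V_1$ have scattering length $a$, and put $v^m=\min(v,m)$. At fixed $N$ and $L$,
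$$E^{(j)}(v^m)\uparrow E^{(j)}(v),\qquad a(v^m)\uparrow a .$$
Indeed, suppose that $\lim_mE^{(j)}(v^m)$ is finite. Along a subsequence, the first $j+1$ eigenfunctions converge weakly in $H^1$, strongly in $L^2$ and almost everywhere. By lower semicontinuity and Fatou's lemma, the Rayleigh quotient for $v$ is at most $\lim_mE^{(j)}(v^m)$ on the span of the limits. This proves the first statement. The same argument, applied to the minimizers that define $a(v^m)$, proves the second.

It follows that $\beta_{a(v^m)}\to\beta_a$. The constant in (18) is independent of $m$, so we may pass to the limit. Thus (18) holds for $v$ when $j=0$. When $N\rho\le c$, it also holds for every $j$ such that $\gamma_j(v)\le(K+1)\rho$ or $\gamma_j(\beta_ab)\le(K+1)\rho$.

**Step 4: conclusion.** Apply (18) with $j=0$ to $v$ and to $\tilde v$. This proves the first bound in part 1. Dividing by $L^3$ and taking the thermodynamic limit gives the second.

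For part 2, first apply (18) to $\tilde v$. This also gives $\gamma_j(\beta_ab)\le(K+1)\rho$. So (18) applies to $v$, and part 2 follows. ∎

**Proof of the Corollary.** Choose a bounded, radial, compactly supported $\tilde v\ge0$ with $a(\tilde v)=a(v)$. The statements (1)–(3) hold for $\tilde v$ by [BOSS], [BBCS] and [COSS]. Part 1 of Theorem 1 transfers (1) to $v$.

For the Gross–Pitaevskii regime take $L=N$. Then $\rho=N^{-2}$, $L=\rho^{-1/2}$, $N\rho=1/N$ and $\mathcal E_N^{(j)}=N^2E^{(j)}$. Fix $j$. By (2) for $\tilde v$, part 2 of Theorem 1 applies with $K=\lambda_j+1$ for all large $N$. It gives
$$|\mathcal E_N^{(j)}(v)-\mathcal E_N^{(j)}(\tilde v)|\le C_j\,N^2\cdot N\rho^2=C_j/N .$$
This is smaller than the error terms in (2) and (3). ∎
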